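# The topological section conjecture in variation at least two, and choosing points on plane curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the topological analogue of Grothendieck's section conjecture for every family of hyperbolic curves over a smooth complex quasi-projective variety whose image in moduli has dimension at least two. In particular, if the fibres are compact, every continuous section is homotopic to a unique algebraic section. We deduce that for $d\ge4$ there is no $n\geq 1$ for which one can continuously choose $n$ points on every smooth plane curve of degree $d$. We also determine exactly which $n$ are possible for cubics, and we prove Farb's conjecture that the universal smooth hypersurface of degree at least three has no continuous section.

## 1. Introduction

Let $U_{d,N}$ be the space of smooth degree $d$ hypersurfaces in $\mathbb{CP}^N$, and put $U_d=U_{d,2}$. An *$n$-multisection* is a continuous choice of $n\ge1$ distinct unordered points on each of these hypersurfaces. Farb asked when one exists [Fa, Question 3.1]. He conjectured that none exists for $n=1$, $d\ge3$, $N\ge2$ [Fa, Conjecture 3.2]. Behind these questions is the expectation that continuous choices of points should come from algebraic geometry.

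### Previous results

For plane cubics, W. Chen proved that $9\mid n$ [Ch]. Banerjee and Chen excluded $n=18$ and constructed multisections for all $n\equiv0,9,27,36,72,81,99\pmod{108}$ [BC]. Yao excluded $n\equiv18\pmod{36}$, leaving open $n\equiv45,63\pmod{108}$ [Ya]. Beyond plane cubics, [Fa] lists even the case $n=1$ as open.

Xu asked whether the algebraic sections of a Kodaira fibration correspond bijectively to the splittings of its sequence of fundamental groups [Xu]. This is a topological form of Grothendieck's section conjecture. Lee and Serván showed in the appendix to [Xu] that it fails. The base in their examples is a curve.

The positive results I know of concern universal curves over moduli spaces and closely related families; see Hain [Ha] and Luo–Watanabe [LW2]. L. Chen and Salter proved that the Birman exact sequence splits over no finite-index subgroup in genus $g\ge4$ [CS]. Luo and Watanabe treated genus $3$ for finite-index subgroups containing the Johnson subgroup [LW1].

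### New results

Let $B$ be a smooth connected complex quasi-projective variety. A *family of hyperbolic curves* $f:X\to B$ is a smooth projective family of connected genus $g$ curves, minus a divisor that is finite étale of degree $r\ge0$ over $B$, where $2g-2+r>0$. Its *variation* is the dimension of the image of $B$ in the moduli space of $r$-punctured genus $g$ curves. For a fibre $S$ there is an exact sequence
$$1\to\pi_1S\to\pi_1X\to\pi_1B\to1. \tag{1}$$
A splitting of (1) is *cuspidal* if its image normalizes a subgroup of $\pi_1S$ generated by a loop around a puncture. If $r=0$, no splitting is cuspidal.

**Theorem A.** *If $f$ has variation at least two, the natural map*
$$\{\text{algebraic sections of }f\}\longrightarrow\{\text{non-cuspidal splittings of }(1)\}/\pi_1S\text{-conjugacy}$$
*is a bijection. In particular, if the fibres are compact, every continuous section is homotopic through sections to a unique algebraic section.*

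There is no hypothesis on the monodromy, and $B$ need not be compact. By the Lee–Serván examples, the bound on the variation is sharp.

The next theorem answers Farb's existence question for continuous multisections of plane curves in every degree $d\geq 3$.

**Theorem B.**

1. *Let $d\ge4$. The universal plane curve of degree $d$ has no continuous section over any finite cover of $U_d$. In particular, it has no $n$-multisection for any $n$.*
2. *The universal plane cubic has an $n$-multisection if and only if $n\equiv0,9,27,36,72,81$ or $99\pmod{108}$.*

**Theorem C.** *For all $d\ge3$ and $N\ge2$, the universal hypersurface over $U_{d,N}$ has no continuous section.*

**Corollary D.** *For $g\ge3$, the Birman sequence $1\to\pi_1S_g\to\mathrm{Mod}_{g,1}\to\mathrm{Mod}_g\to1$ splits over no finite-index subgroup of $\mathrm{Mod}_g$.*

### Method

A splitting of (1) is a homomorphism from $\pi_1B$ to the mapping class group of $S$ with one more marked point. Following Siu's method [Si], we realize it by a harmonic map to Teichmüller space and prove that this map is holomorphic. The main analytic input is a theorem of Daskalopoulos and Mese [DM], which requires finite energy and real rank at least three. (Their preprint [DM2] develops an infinite-energy theory, which we do not use.)

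Neither requirement is automatic. A continuous section might have pseudo-Anosov monodromy around a divisor at infinity, which would force infinite energy. Section 3 excludes this by intersection theory. Section 4 verifies the rank condition and proves Theorem A. Section 5 deduces Theorem B(1) and Corollary D. Sections 6 and 7 prove Theorems B(2) and C. They are independent of Theorem A and develop the finite-group idea of [Ch].

## 2. Preliminaries

A *multicurve* is a set of disjoint, pairwise non-isotopic, essential, non-peripheral simple closed curves, taken up to isotopy. A *multitwist* is a product of powers of the Dehn twists $T_c$ about the curves of a multicurve. A group of mapping classes is *reducible* if it preserves a nonempty multicurve. It is *sufficiently large* if it contains two independent pseudo-Anosov elements.

We use the following known results. Here $\mathcal T$ is the Teichmüller space of any hyperbolic surface of finite type.

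**(F1)** $\mathcal T$ is a contractible bounded domain on which the mapping class group acts properly discontinuously. The Weil–Petersson metric is Kähler, geodesically convex and of negative sectional curvature, and its completion $\overline{\mathcal T}$ is CAT(0) [W1]. Distances refer to this metric unless stated otherwise. The Teichmüller metric equals the Kobayashi metric [Ro, EK] and dominates a multiple of the Weil–Petersson metric. Hence holomorphic and antiholomorphic maps $\mathbb H^k\to\mathcal T$ are Lipschitz.

**(F2)** For a multicurve $\sigma$, the twists $T_c$ with $c\in\sigma$ have a common fixed point in $\overline{\mathcal T}$, represented by a nodal curve. Plumbing this curve gives a holomorphic map $\Phi:\mathbb H^\sigma\to\mathcal T$ with bounded image and $\Phi(\tau+e_c)=T_c\Phi(\tau)$ [W1].

**(F3)** The mapping class group has a torsion-free subgroup of finite index consisting of *pure* elements. A pure element preserves each curve of its canonical reduction system and each complementary component, and is the identity or pseudo-Anosov on each component. A pseudo-Anosov element generates a finite-index subgroup of its centralizer. Every subgroup is finite, reducible, virtually infinite cyclic, or sufficiently large [Iv, MP].

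**(F4)** A non-isotrivial family of hyperbolic curves over a smooth algebraic curve has infinite, irreducible monodromy [Sh]. By restriction to curves, the same holds over $B$.

**(F5)** Consider a stable pointed curve with smooth generic fibre over a smooth projective curve. The relative cotangent line at any marked point has degree $\ge0$, with equality only if the moduli map is constant. This is Arakelov's positivity; for pointed curves see [W2], where the class is represented by a Takhtajan–Zograf Kähler form. The normal bundle of the boundary branch of $\overline{\mathcal M}_{g,r}$ along which a given node persists is the tensor product of the two tangent lines at that node [ACG, Ch. XIII].

**(F6)** (Daskalopoulos–Mese [DM, Theorem 1.2 and Corollary 1.3], with the existence theorem [DW, Corollary 1.3].) Let $M$ be a complete Kähler manifold of finite volume with finitely generated fundamental group. Let $\rho$ be a homomorphism from $\pi_1M$ to the mapping class group with sufficiently large image. If there is a finite-energy $\rho$-equivariant map $\widetilde M\to\mathcal T$, then there is a finite-energy $\rho$-equivariant pluriharmonic map $u:\widetilde M\to\mathcal T$. If $du$ has real rank $\ge3$ somewhere, then $u$ is holomorphic or antiholomorphic.

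### Reformulation

Put $\Gamma=\pi_1B$ and $S^*=S\setminus\{*\}$. From now on $\mathcal T$ and $\mathcal T^*$ are the Teichmüller spaces of $S$ and $S^*$. Let $\rho_0:\Gamma\to\mathrm{Mod}(S)$ be the monodromy, and let $\mu:\widetilde B\to\mathcal T$ be the equivariant holomorphic classifying map.

The sequence (1) is the pullback of the Birman sequence by $\rho_0$. So its splittings are the lifts
$$\rho:\Gamma\to\mathrm{Mod}(S,*)$$
of $\rho_0$. By Bers [Be], the forgetful map $\varpi:\mathcal T^*\to\mathcal T$ is the fibrewise universal cover of the universal punctured curve. Hence $\rho$ comes from a holomorphic section exactly when there is a $\rho$-equivariant holomorphic map $u:\widetilde B\to\mathcal T^*$ with $\varpi u=\mu$.

**Lemma 2.1.** *A nonnegative, locally Lipschitz subharmonic function on a punctured disc with finite Dirichlet integral is bounded near the puncture. It therefore extends subharmonically across it.*

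*Proof.* Its mean $m(s)$ over the circle $|z|=e^{-s}$ is convex in $s$, and $\int^\infty m'(s)^2\,ds<\infty$. Hence $m'\le0$, and $m$ is bounded. Now apply the sub-mean-value inequality on unit discs in the coordinate $\log z$. ∎

The next lemma is a form of the Imayoshi–Shiga rigidity theorem [IS].

**Lemma 2.2.** *Let $v_1,v_2$ be maps from $\widetilde B$ to a Teichmüller space, equivariant for the same homomorphism. Suppose $v_1$ is holomorphic and nonconstant, and $v_2$ is holomorphic or antiholomorphic. Then $v_1=v_2$.*

*Proof.* Restrict to a smooth connected hyperbolic algebraic curve $C\subset B$ on which $v_1$ is nonconstant. Such locally closed curves cover a dense subset of $B$.

Both maps are harmonic, so $h=d(v_1,v_2)$ is subharmonic on $C$. By (F1), $h$ is Lipschitz for the hyperbolic metric of $C$, which has finite area. By Lemma 2.1 it extends subharmonically to the compactification of $C$, so it is constant.

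Suppose $h>0$. Since the curvature is strictly negative, the second variation formula and $\Delta h=0$ force the image of $dv_1$ to be tangent to the geodesic from $v_1$ to $v_2$. Then $v_1|_C$ has real rank at most one, which is impossible for a nonconstant holomorphic map. ∎

**Lemma 2.3.** *Assume the variation is at least two. A lift $\rho$ is cuspidal if and only if its image is reducible. Otherwise its image is sufficiently large.*

*Proof.* Suppose $\rho(\Gamma)$ preserves a nonempty multicurve in $S^*$. By (F4), none of its curves remains non-peripheral in $S$. So it is a single curve, bounding a disc that contains $*$ and one puncture of $S$.

Let $c\in\pi_1(S,*)$ be the loop in this disc around the puncture. The stabilizer of the curve equals the normalizer of $\langle c\rangle$ in $\mathrm{Mod}(S,*)$. Indeed, the first lies in the second, and both are extensions of the stabilizer of the puncture in $\mathrm{Mod}(S)$ by $\langle c\rangle$. All loops around a given puncture are conjugate up to inversion, so the first assertion follows.

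By (F3), it remains to show that the infinite group $\rho_0(\Gamma)$ is not virtually cyclic. If it were, then after passing to a finite cover it would be generated by an element $\phi$ of infinite order. The map $\phi\circ\mu$ would also be equivariant, so $\phi\circ\mu=\mu$ by Lemma 2.2. This contradicts proper discontinuity. ∎

## 3. No pseudo-Anosov monodromy at infinity

Assume the variation is at least two, and let $\rho$ be a lift of $\rho_0$. Replace $B$ by a finite Galois cover so that the punctures are labelled and both $\rho_0$ and $\rho$ take values in pure torsion-free subgroups as in (F3). Call the second subgroup $\Lambda$.

Choose a smooth projective compactification $\overline B$, with simple normal crossing boundary $D=\bigcup D_i$, on which the moduli map extends to $\bar\mu:\overline B\to\overline M_{g,r}$. Let $\gamma_i$ be a meridian of $D_i$. By stable reduction a power of $\rho_0(\gamma_i)$ is a multitwist, so by purity $\rho_0(\gamma_i)$ is one. The family therefore extends to a stable pointed curve $\mathcal C\to\overline B$ (see [dJO, Mo]).

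For $x\in\overline B$, take a small polydisc $V_x$ about $x$, and identify $S$ with a fibre over $V_x\setminus D$. Each node $q$ of $\mathcal C_x$ has a local equation $\xi\eta=t_q$, where $t_q$ is a unit times a nonconstant monomial in the local equations of the $D_i$. The vanishing cycles $c_q$ form a multicurve $\sigma_x\subset S$, and for $x\in D_i$,
$$\rho_0(\gamma_i)=\prod_qT_{c_q}^{\,\operatorname{ord}_{D_i}t_q}. \tag{2}$$
The irreducible components of $\mathcal C_x$ correspond to the components of $S\setminus\sigma_x$.

**Proposition 3.1.** *Every $\rho(\gamma_i)$ is a multitwist, possibly trivial.*

*Proof.* A general complete intersection surface in $\overline B$ meets every $D_i$ transversally, and the family over it has variation two. So we may assume $\dim B=2$.

We will construct an effective divisor $L$ from the dilatations of the $\rho(\gamma_i)$, and show that $L$ is both nef and contracted by $\bar\mu$.

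**Step 1. Definition of $L$.** A pseudo-Anosov component of $\rho(\gamma_i)$ not containing the puncture $*$ would survive, after filling in $*$, as a pseudo-Anosov component of the multitwist $\rho_0(\gamma_i)$. This is impossible. So $\rho(\gamma_i)$ has at most one pseudo-Anosov component $Y_i$, and $*$ is a puncture of it.

Let $\ell_i>0$ be the logarithm of the dilatation on $Y_i$, and put $\ell_i=0$ if there is no such component. Set
$$L=\sum_i\ell_iD_i.$$
We must show $L=0$. Write $|L|$ for its support.

**Step 2. $L$ is nef.** It suffices to show $L\cdot D_i\ge0$ when $\ell_i>0$. Let $D_i^\circ$ be $D_i$ minus the other components of $D$. Let $G_i$ be the fundamental group of a punctured tubular neighbourhood of $D_i^\circ$.

The meridian $\gamma_i$ is central in $G_i$. So $\rho(G_i)$ preserves $Y_i$ and acts on it through the centralizer of a pseudo-Anosov class. The logarithm of the factor by which an element scales the unstable measured foliation is a homomorphism $\chi_i:G_i\to\mathbb R$, normalized by $\chi_i(\gamma_i)=\ell_i$.

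For $x\in D_i\cap D_j$ with $j\ne i$, let $\gamma_{j,x}\in G_i$ be the meridian of $D_j$ at $x$. If $\chi_i(\gamma_{j,x})\ne0$, then $\rho(\gamma_{j,x})$ is pseudo-Anosov on $Y_i$, with logarithmic dilatation $|\chi_i(\gamma_{j,x})|$. Thus $|\chi_i(\gamma_{j,x})|\le\ell_j$ in all cases.

The normal bundle of $D_i$ has degree $D_i^2$, which gives the standard relation [Mu]
$$D_i^2\,\gamma_i+\sum_{j\ne i}\ \sum_{x\in D_i\cap D_j}\gamma_{j,x}=0\quad\text{in }H_1(G_i).$$
Applying $\chi_i$ gives
$$0\le\ell_iD_i^2+\sum_{j\ne i}\ell_j\,D_i\cdot D_j=L\cdot D_i.$$

**Step 3. Some components of the fibres are constant along $L$.** For each $D_i\subset|L|$, choose a finite map $\nu_i:D_i'\to D_i$ from a smooth connected curve over which all components, nodes and branches of the generic fibre are defined. Separating the branches at these nodes decomposes the pullback of $\mathcal C$ into stable pointed curves over $D_i'$ with smooth generic fibres. Call these the *parts* over $D_i$.

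A part is *constant* if its moduli map is constant. In that case all its fibres are smooth. So each fibre is the normalization of a single component of a fibre of $\mathcal C$, and every node on that component is a specialization of a node of the generic fibre.

A *constant system* $W$ assigns to each $x\in|L|$ a nonempty set $W_x$ of irreducible components of $\mathcal C_x$, subject to the following condition. For each $D_i\subset|L|$ there is a set $W_i$ of constant parts whose fibres at any $x'\in D_i'$ give exactly the members of $W_{\nu_i(x')}$. We now construct a constant system.

Let $x\in D_i\subset|L|$, and let $Z_x\subset S$ be obtained from $Y_i$ by filling in $*$. It has negative Euler characteristic. Indeed, $Y_i$ supports a pseudo-Anosov class, so otherwise $Y_i$ would be a torus whose only end is $*$, and $S$ would be a closed torus.

If $x$ also lies on $D_j\subset|L|$, then $\rho(\gamma_i)$ and $\rho(\gamma_j)$ commute. Their pseudo-Anosov components are therefore equal or disjoint, and both contain $*$. So $Z_x$ is well defined.

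The local monodromy preserves $Z_x$. By (2), it contains a multitwist involving every curve of $\sigma_x$, so $\partial Z_x$ does not cross $\sigma_x$. Fix a complete finite-area hyperbolic metric on $S$. Realize $\sigma_x$ by geodesics, and realize $Z_x$ as an open subsurface with geodesic boundary and cusps. Let $W_x$ be the set of components of $\mathcal C_x$ for which the corresponding component of $S\setminus\sigma_x$ meets $Z_x$. It is nonempty.

Over $D_i^\circ$ the pair $(\sigma_x,Z_x)$ is locally constant, so the sets $W_x$ determine a set $W_i$ of parts. Take one of them, and let $P$ be the corresponding component of $S\setminus\sigma_x$ at a general $x\in D_i^\circ$. The monodromy of this part consists of restrictions to $P$ of elements of $\rho_0(G_i)$. There are two cases.

* If $P\not\subset Z_x$, the curves of $\partial Z_x$ lying inside $P$ form a nonempty invariant multicurve. So the monodromy of the part is reducible.
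* Suppose $P\subset Z_x$, and let $h\in G_i$. By (F3), there are integers $k>0$ and $m$ such that $\rho(h^k\gamma_i^m)$ is the identity on $Y_i$. Then $\rho_0(h^k\gamma_i^m)$ is the identity on $Z_x$, and hence on $P$. By (2), $\rho_0(\gamma_i)$ is also the identity on $P$. So the monodromy of the part is a torsion group, and is finite by (F3).

In both cases the part is constant, by (F4).

Finally, let $x\in D_i$ be a crossing point and $y\in D_i^\circ$ a nearby point. Then $\sigma_y\subset\sigma_x$ and $Z_y=Z_x$. By constancy, the components of $S\setminus\sigma_y$ that meet $Z_y$ contain no further curve of $\sigma_x$. They are therefore exactly the components of $S\setminus\sigma_x$ that meet $Z_x$. So $W$ is a constant system.

**Step 4. Constancy spreads across nodes.** Let $W$ be any constant system. Let $W_x^+$ be the set of components of $\mathcal C_x$ that meet a member of $W_x$. We claim that $W^+$ is a constant system.

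Let $N_x$ be the set of nodes lying on a member of $W_x$. Since the parts in each $W_i$ are constant, for $y\in|L|$ near $x$ the set $N_y$ consists exactly of the continuations of the nodes in $N_x$, all of which persist. Hence the local equations $\prod_{q\in N_x}t_q=0$ glue to an effective divisor $E$ on a neighbourhood of $|L|$.

Write $E=\sum_{D_j\subset|L|}a_jD_j+E'$. Here $a_j\ge0$, and $E'$ is a nonnegative combination of discs in the other components of $D$, transverse to $|L|$. Since $L$ is nef,
$$\sum_i\ell_i\deg\mathcal O(E)|_{D_i}\ \ge\ \sum_ja_j\,D_j\cdot L\ \ge\ 0. \tag{3}$$

By (F5), $\nu_i^*\mathcal O(E)$ is the tensor product of the tangent lines to the two branches at each of the selected nodes, and each factor has degree $\le0$. By (3), every factor has degree zero. By (F5) again, every part carrying one of these branches is constant. These parts, together with $W_i$, show that $W^+$ is a constant system.

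**Step 5. Conclusion.** The fibres of $\mathcal C$ are connected and have a bounded number of components. Iterating Step 4 shows that every part over every $D_i\subset|L|$ is constant. Thus $\bar\mu$ contracts each such $D_i$.

Let $H$ be the pullback by $\bar\mu$ of an ample divisor. Then $H\cdot L=0$, and $H^2>0$ because the variation is two. Since $L$ is nef, $L^2\ge0$. By the Hodge index theorem, $L$ is numerically trivial. As $L$ is effective, $L=0$. ∎

## 4. Proof of Theorem A

Removing an algebraic section from $X$ gives a non-isotrivial family with fibre $S^*$ and monodromy $\rho$. So the splitting is non-cuspidal, by (F4) and Lemma 2.3. Injectivity of the map in Theorem A follows from Lemma 2.2.

For surjectivity, let $\rho$ be non-cuspidal. Its image is sufficiently large, and this persists on finite-index subgroups. We seek an equivariant holomorphic map $u:\widetilde B\to\mathcal T^*$ with $\varpi u=\mu$.

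It suffices to find one that is equivariant for a normal subgroup $\Gamma'$ of finite index. Indeed, for $\gamma\in\Gamma$ the map $\rho(\gamma)^{-1}u\gamma$ is then also $\Gamma'$-equivariant, so it equals $u$ by Lemma 2.2. We may therefore work in the setting of Section 3.

We may also enlarge $B$ by dropping from $D$ all components with $\rho(\gamma_i)=1$. The homomorphism $\rho$ factors through the new fundamental group, and by (2) the family is smooth over the new base. Thus we assume that **every $\rho(\gamma_i)$ is a nontrivial multitwist.**

Give $B$ a complete finite-volume Kähler metric of Poincaré type. In coordinates where $D=\{z_1\cdots z_k=0\}$, it is comparable to
$$\sum_{j\le k}\frac{|dz_j|^2}{|z_j|^2\log^2|z_j|}+\sum_{j>k}|dz_j|^2.$$
Write $z_j=e^{2\pi iw_j}$ for $j\le k$. Since the local meridians commute, there is a single multicurve $\sigma\subset S^*$ with $\rho(\gamma_j)=\prod_{c\in\sigma}T_c^{m_{jc}}$ for all $j\le k$.

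**Lemma 4.1.** *There is a finite-energy $\rho$-equivariant map $\widetilde B\to\mathcal T^*$.*

*Proof.* Call an equivariant map *tame at* $x\in\overline B$ if, for a small polydisc $V$ about $x$, it is Lipschitz with bounded image on each component of the preimage of $V\setminus D$.

Tame maps exist locally. Away from $D$, take a locally constant map. Near $D$, compose the map $\Phi$ of (F2) with
$$\tau_c=i+\sum_{j\le k}\bigl(m_{jc}\operatorname{Re}w_j+i\,|m_{jc}|\operatorname{Im}w_j\bigr).$$
The result is equivariant and has bounded image. It is Lipschitz by (F1), since $|d\tau_c|/\operatorname{Im}\tau_c\le\sum_j|dw_j|/\operatorname{Im}w_j$.

Let $v,v'$ be tame at $x$, and let $\chi:\overline B\to[0,1]$ be smooth. The geodesic interpolation $(1-\chi)v+\chi v'$ is tame at $x$, because by convexity its derivative is bounded by $|dv|+|dv'|+d(v,v')\,|d\chi|$.

Cover $\overline B$ by finitely many open sets $V_\alpha'\Subset V_\alpha$, with a tame map $u_\alpha$ over each $V_\alpha$. Choose $\chi_\alpha$ supported in $V_\alpha$ and equal to $1$ on $V'_\alpha$. Start with any smooth equivariant map $v_0$, and put $v_\alpha=(1-\chi_\alpha)v_{\alpha-1}+\chi_\alpha u_\alpha$. Then $v_\alpha$ is tame on $V_1'\cup\dots\cup V_\alpha'$. The last map is Lipschitz, and $B$ has finite volume. ∎

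By (F6), there is an equivariant pluriharmonic map $u:\widetilde B\to\mathcal T^*$ of finite energy. Since $\Lambda$ acts freely, $u$ descends to a map of manifolds $\bar u:B\to\Lambda\backslash\mathcal T^*$.

**Lemma 4.2.** *The map $\bar u$ is proper.*

*Proof.* Let $x\in D$, and work on a closed polydisc $|z_j|\le\varepsilon$ about $x$. By (F2), the local monodromy fixes a point $P\in\overline{\mathcal T^*}$. So $h=d(u,P)$ is single-valued on the polydisc minus $D$. It is continuous and plurisubharmonic, because $u$ is pluriharmonic and $d(\cdot,P)$ is convex.

Fix $j\le k$. By Fubini's theorem, $h$ has finite Dirichlet integral on almost every punctured disc in the $z_j$ direction. By Lemma 2.1, on such a disc $h$ is at most its maximum on the circle $|z_j|=\varepsilon$. By continuity, this holds for all punctured discs in that direction. Applying it for $j=1,\dots,k$ in turn bounds $h$ by its maximum $R$ on the compact set $|z_1|=\dots=|z_k|=\varepsilon$.

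A harmonic map from a Euclidean disc of radius $s$ into a ball of radius $R$ about $P$ satisfies $|du|\le cR/s$ at the centre, with $c$ absolute. Indeed, $\Delta\,d(u,P)^2\ge2|du|^2$ bounds the energy on the disc of radius $s/2$ by a multiple of $R^2$, and $|du|^2$ is subharmonic by Bochner's formula.

Apply this in the variable $w_1$, with $s=\frac12\operatorname{Im}w_1$. Integrating from $w_1$ to $w_1+1$ gives
$$d\bigl(u(b),\rho(\gamma_1)u(b)\bigr)\le\frac{2cR}{\operatorname{Im}w_1}\longrightarrow0\qquad\text{as }b\to x.$$
Here $\rho(\gamma_1)\ne1$. Over a compact subset of $\Lambda\backslash\mathcal T^*$, nontrivial elements of $\Lambda$ have displacement bounded below. So $\bar u(b)$ leaves every compact set as $b\to x$. ∎

**Lemma 4.3.** *The differential $du$ has real rank at least three somewhere.*

*Proof.* Suppose the rank is everywhere at most one. By Sampson's theorem [Sa], the image of $u$ is a point or a geodesic interval. The group $\rho(\Gamma)$ acts freely, properly and isometrically on it, so it is cyclic. This contradicts Lemma 2.3.

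Suppose the maximal rank is two. For holomorphic coordinate fields $\xi,\eta,\zeta$, pluriharmonicity gives $\nabla_\xi\,du(\bar\zeta)=0$, and hence $R(du\,\xi,du\,\eta)\,du\,\bar\zeta=0$. At a point of rank two, choose an orthonormal basis $e_1,e_2$ of the image of $du$, and write $du\,\xi\wedge du\,\eta=c\,e_1\wedge e_2$. Then
$$0=\langle R(du\,\xi,du\,\eta)\,du\,\bar\eta,\ du\,\bar\xi\rangle=|c|^2K(e_1,e_2),$$
where the metric is extended bilinearly. Since $K<0$, we get $c=0$. So $du$ has complex rank one on $T^{1,0}B$, and its real kernel is a complex hyperplane.

Fix a point $b$ of rank two. Choose a smooth map $q:\Lambda\backslash\mathcal T^*\to\mathbb R^2$ such that $q\bar u$ is a submersion at $b$. By Sard's theorem, the regular level sets of $q\bar u$ are dense near $b$.

Let $F$ be a component of a regular level set. Along $F$ the rank of $d\bar u$ is exactly two, so $TF=\ker d\bar u$. Thus $F$ is a complex hypersurface on which $\bar u$ is constant. By Lemma 4.2, $F$ is compact.

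Since $\bar u|_F$ is constant, $\rho$ is trivial on $\pi_1F$, and hence so is $\rho_0$. Therefore $\mu$ induces a holomorphic map from $F$ to the bounded domain $\mathcal T$, and this map is constant. So $d\mu$ has complex rank at most one near $b$, and hence everywhere. This contradicts the assumption on the variation. ∎

By (F6), $u$ is holomorphic or antiholomorphic. The maps $\mu$ and $\varpi u$ are both $\rho_0$-equivariant, so Lemma 2.2 gives $\varpi u=\mu$. As $\mu$ is nonconstant and holomorphic, $u$ is holomorphic. Returning to the original base, we obtain a holomorphic section $s$ inducing the given splitting.

It remains to see that $s$ is algebraic. This is standard, by the Kodaira–Parshin construction. To $x\in X_b$ associate the compactification of a characteristic finite cover of $X_b\setminus\{x\}$, of fixed type, of genus $h\ge2$ and ramified at every puncture. Jacobians with level structure give a morphism $X'\to\mathcal A_h[3]$ on a finite étale cover $X'$ of $X$. By Torelli's theorem and the finiteness of automorphism groups, $X'\to B\times\mathcal A_h[3]$ is quasi-finite.

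The section $s$ lifts to $s':B'\to X'$ on a finite étale cover $B'$ of $B$. The composite $B'\to\mathcal A_h[3]$ is algebraic by Borel's theorem [Bo]. The preimage of its graph in $B'\times_BX'$ is an algebraic set of dimension $\dim B$. The graph of $s'$ is an irreducible analytic component of this set, so it is algebraic. Hence $s$ is algebraic.

Finally, since the fibre is aspherical, sections inducing conjugate splittings are homotopic through sections. This proves Theorem A. ∎

## 5. Plane curves of degree at least four

Consider the following families of smooth plane curves, where the $a_i\in\mathbb C$ are distinct:
$$z^d=y\prod_{i=1}^{d-1}(x-a_iy)\quad(d\ge5),\qquad\qquad z^3y=\prod_{i=1}^4(x-a_iy)\quad(d=4). \tag{4}$$
The function $\pi=x/y$ makes each curve a cyclic cover of $\mathbb P^1$, of degree $e=d$ or $e=3$ respectively. It is totally branched over $A=\{a_i\}\cup\{\infty\}$, and $m=|A|\ge5$. If we fix $a_1,a_2$ and vary the other $a_i$, the universal cover of the parameter space is the Teichmüller space $\mathcal T_{0,m}$.

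The following proposition adapts the norm-one projection argument of Hubbard [Hu] and Earle–Kra [EK].

**Proposition 5.1.** *Every holomorphic section of the family (4) over $\mathcal T_{0,m}$ takes its values in the ramification points of $\pi$.*

*Proof.* Let $g$ be the genus of the curves. A section gives a holomorphic map $u:\mathcal T_{0,m}\to\mathcal T_{g,1}$ lifting the classifying map to $\mathcal T_g$. Suppose that on some curve $C$ it picks an unramified point $p$.

Let $Q(C,p)$ and $Q(A)$ be the spaces of quadratic differentials with at most simple poles, at $p\in C$ and at $A\subset\mathbb P^1$ respectively. These are the cotangent spaces of the two Teichmüller spaces, and their $L^1$ norms are dual to the Teichmüller metrics. By Royden's theorem, the coderivative $u^*:Q(C,p)\to Q(A)$ has norm at most one. On holomorphic differentials it is the coderivative of the classifying map, which is the trace $\pi_*$.

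For $\phi\in Q(A)$, the differential $\pi^*\phi$ is holomorphic, with $u^*\pi^*\phi=e\phi$ and $\|\pi^*\phi\|=e\|\phi\|$. Choose $\psi\in Q(C,p)$ with a pole at $p$. After subtracting $e^{-1}\pi^*u^*\psi$, we may assume $u^*\psi=0$. Then
$$\|\pi^*\phi+t\psi\|\ \ge\ \|e\phi\|=\|\pi^*\phi\|\qquad(t\in\mathbb C).$$
Differentiating at $t=0$ and pushing forward gives
$$\int_{\mathbb P^1}\pi_*\psi\,\frac{\bar\phi}{|\phi|}=0\qquad\text{for all nonzero }\phi\in Q(A). \tag{5}$$
The differential $\pi_*\psi$ is integrable. It is nonzero, since it has a pole at $\pi(p)$.

Let $\xi$ be the coordinate on $\mathbb C$. Write $\pi_*\psi=\Psi(\xi)\,d\xi^2$ and $\varphi(\xi)=\prod_{i=1}^4(\xi-a_i)^{-1}$. For every $w\in\mathbb C$, the differential $(\xi-w)\varphi(\xi)\,d\xi^2$ lies in $Q(A)$. So (5) says that $k*K=0$, where
$$k=\Psi\,\bar\varphi/|\varphi|\in L^1(\mathbb C),\qquad K(\xi)=\bar\xi/|\xi|\in L^\infty(\mathbb C).$$
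By Wiener's theorem [Ru, Theorem 9.3], the Fourier transform $\hat k$ vanishes on the support of $\hat K$. That support is invariant under rotations and dilations. It is not contained in $\{0\}$, because $K$ is not a polynomial. So it is the whole plane, and $k=0$. This is a contradiction. ∎

*Proof of Theorem B(1).* Suppose there is a continuous section over a finite cover $B\to U_d$. We may assume $B$ is connected. It is quasi-projective, and the family has variation $\binom{d+2}2-9\ge6$. By Theorem A there is an algebraic section $s$ over $B$.

Let $b\in B$ lie over a curve that has the form (4) in some system of projective coordinates. The corresponding map $\mathcal T_{0,m}\to U_d$ lifts to $B$ through $b$. By Proposition 5.1, $s(b)$ is a ramification point for that presentation. This holds for every such system of coordinates.

For $d\ge5$, take $b$ over the Fermat curve $x^d+y^d+z^d=0$. A linear change of $(x,y)$ puts it in the form (4), so $s(b)$ lies on $z=0$. By symmetry it also lies on $x=0$ and on $y=0$. This is impossible.

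For $d=4$, take $b$ over the curve $x^4=y(z^3-y^3)$, that is, $z^3y=x^4+y^4$. Its ramification points satisfy $z/y\in\{0,\infty\}$. The linear involution
$$(x,y,z)\mapsto\Bigl(x,\ \frac{z-y}{\sqrt3},\ \frac{z+2y}{\sqrt3}\Bigr)$$
preserves the equation. It gives a second presentation, whose ramification points satisfy $z/y\in\{-2,1\}$. The two sets are disjoint, which is again a contradiction.

An $n$-multisection is a finite cover of $U_d$ with a tautological section, so none exists. ∎

*Proof of Corollary D.* Suppose the sequence splits over a finite-index subgroup $\Gamma$. We may assume $\Gamma$ lies in the level-three subgroup. Then $\Gamma\backslash\mathcal T_g$ is smooth and quasi-projective, and carries a universal curve of variation $3g-3$. Theorem A gives a holomorphic section of the universal curve over $\mathcal T_g$. Hubbard proved that there is none for $g\ge3$ [Hu]. ∎

## 6. Plane cubics

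*Proof of Theorem B(2).* The torsion construction and [BC, Theorem 1.9] give multisections of every positive degree
$$n=9(\epsilon_1+3\epsilon_2+8\epsilon_3+12k),\qquad\epsilon_i\in\{0,1\},\quad k\ge0.$$
These are exactly the listed values. We prove that no others occur.

Let $C$ be the Fermat cubic. Dolgachev and Libgober [DL] (see also [BC, §3.1]) give an exact sequence
$$1\to K\to\pi_1U_3\to\mathrm{SL}_2(\mathbb Z)\to1,$$
in which the surjection is the action on $H_1(C)$. Here $K\subset\mathrm{SL}_3(\mathbb C)$ is the Heisenberg group of order $27$, included by the orbit map $\mathrm{SL}_3(\mathbb C)/K\to U_3$. Its noncentral elements act on $C$ as nontrivial translations.

Suppose an $n$-multisection picks the set $\Sigma\subset C$. It gives a monodromy homomorphism $\theta:\pi_1U_3\to\mathrm{Mod}(C\setminus\Sigma)$.

As in [Ch], no noncentral $k\in K$ fixes a point of $\Sigma$ under $\theta$. Otherwise the bundle $\mathrm{SL}_3(\mathbb C)\times_{\langle k\rangle}C\to\mathrm{SL}_3(\mathbb C)/\langle k\rangle$ would have a section. This would embed $\langle k\rangle$ in the fundamental group of the total space, which is $\pi_1(C/\langle k\rangle)\cong\mathbb Z^2$.

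Let $H\subset\pi_1U_3$ be the preimage of a cyclic subgroup of order six. It is finite. By Nielsen realization [Ke], $\theta(H)$ is realized by holomorphic automorphisms preserving $\Sigma$, for some complex structure on $C$. The subgroup $\theta(K)$ acts trivially on $H_1(C)$, so it is realized by translations. It is therefore abelian and acts freely. By the previous paragraph it has order exactly nine.

Thus $\Omega=\Sigma/K$ is an $\mathrm{SL}_2(\mathbb Z)$-set with $n/9$ elements. It embeds $H/K$-equivariantly in the torus $C/\theta(K)$. The group $H/K\cong\mathbb Z/6$ acts faithfully on the homology of this torus, so the action is the rotation action on $\mathbb C/\mathbb Z[e^{2\pi i/3}]$. This action has exactly three non-free orbits, of sizes $1$, $2$ and $3$. The fixed set of $-I$ is the union of the orbits of sizes $1$ and $3$.

Write $\Omega=\Omega_0\sqcup\Omega_1$, where $\Omega_0$ is the fixed set of $-I$. Then
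$$|\Omega_0|\in\{0,1,3,4\},\qquad|\Omega_1|\equiv0\text{ or }2\pmod6.$$
An element of order four in $\mathrm{SL}_2(\mathbb Z)$ has square $-I$, so it generates a group acting freely on $\Omega_1$. Hence $4$ divides $|\Omega_1|$, and $|\Omega_1|\equiv0$ or $8\pmod{12}$. It follows that $n/9\equiv0,1,3,4,8,9$ or $11\pmod{12}$. ∎

## 7. Hypersurfaces

*Proof of Theorem C.* The case $(d,N)=(3,2)$ is Chen's theorem [Ch], so we exclude it. Put $m=N+1\ge3$ and $a=1-d$.

There is an odd prime $p$ such that $a$ has order exactly $m$ in $\mathbb F_p^\times$. To see this, let $m'$ be $2m$, $m/2$ or $m$, according as $m$ is odd, twice an odd number, or divisible by four. Then $m'\ge3$, and it suffices that $d-1$ have order $m'$. Zsigmondy's theorem [Zs] provides such a prime unless $(d-1,m')=(2,6)$, which is the excluded case.

Consider the Klein form
$$F=\sum_{i\in\mathbb Z/m}M_i,\qquad M_i=x_i^{d-1}x_{i+1}.$$
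It is nonsingular. At a singular point, the equations $x_i\partial_iF=0$ give $M_{i-1}=aM_i$, so every $M_i$ vanishes. If $x_j\ne0$, then $x_{j+1}=0$, and $\partial_{j+1}F=x_j^{d-1}\ne0$.

Let $\zeta=e^{2\pi i/p}$, and let $G\subset U(m)$ be generated by $\mathrm{diag}(\zeta^{a^0},\dots,\zeta^{a^{m-1}})$. This group has order $p$, preserves $F$, and acts freely on the unit sphere. Let $\widehat G$ be generated by $G$ and the cyclic permutation of the coordinates, which also preserves $F$. The permutation acts on $G$ by the power $a^{\pm1}\not\equiv1\pmod p$. So every character of $\widehat G$ is trivial on $G$.

Suppose $s$ is a continuous section. As in [Ch], the formula $y(A)=A\cdot s(F\circ A)$ defines a $\widehat G$-equivariant map
$$y:U(m)\to\{F=0\}\subset\mathbb P^{m-1}.$$
The line bundle $y^*\mathcal O(-1)$ descends to $\widehat G\backslash U(m)$.

We have $H^2(U(m);\mathbb Z)=0$ and $H^1(\widehat G;H^1(U(m);\mathbb Z))=\mathrm{Hom}(\widehat G,\mathbb Z)=0$. By the spectral sequence of the covering, every line bundle on $\widehat G\backslash U(m)$ comes from a character of $\widehat G$. Our bundle is therefore trivial on $G\backslash U(m)$. A unit section of it is a $G$-equivariant map
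$$U(m)\to Y:=\{F=0\}\cap S^{2m-1}.$$

Let $t$ generate $H^2(BG;\mathbb F_p)$. The group $G$ acts freely on $Y$, and $\dim Y=2m-3$. So $t^{m-1}$ pulls back to zero on $G\backslash Y$, and hence on $G\backslash U(m)$.

On the other hand, consider the fibration $U(m)\to G\backslash U(m)\to BG$. The generators of $H^*(U(m);\mathbb F_p)$ transgress to the Chern classes of the representation $G\subset U(m)$. The $a^i$ are exactly the $m$-th roots of unity in $\mathbb F_p$. So, for a suitable choice of $t$, the total Chern class is
$$\prod_{i=0}^{m-1}(1+a^it)=1-(-t)^m.$$
Thus only the top generator has nonzero transgression, and $H^j(BG;\mathbb F_p)\to H^j(G\backslash U(m);\mathbb F_p)$ is injective for $j<2m$. In particular $t^{m-1}$ pulls back to a nonzero class. This is a contradiction. ∎
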